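# Instance optimality of adaptive finite element, least-squares and DPG methods in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add one stored number per element to Dörfler's marking. We prove that the resulting adaptive loop, which never coarsens, is instance optimal: every mesh it produces is, up to constants, as good as the best mesh of comparable size. The only hypothesis is a comparison inequality for the estimator. We verify it in any dimension for conforming methods, for least-squares methods with arbitrary $L^2$ data, and for the ultraweak discontinuous Petrov–Galerkin (DPG) method with its built-in estimator. We also verify it for the DPG method and Heuer's primal hybrid methods for Kirchhoff–Love plates. Finally, we show that the least-squares theorem is false for classical Dörfler marking.

## 1. Introduction

Heuer [H] develops a conforming framework for hybrid and DPG methods and proves quasi-optimality on each given mesh. He expects the framework to benefit a posteriori error analysis. We address the question behind that aim: can such methods find a near-best mesh by themselves?

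Let $\eta(T)$ be an error estimator on a mesh $T$, let $n(T)=\#T-\#T_0$, and put
$$\operatorname{opt}(N)=\min\{\eta(T): n(T)\le N\}.$$
An adaptive sequence $(T_\ell)$ is **instance optimal** if
$$\eta(T_\ell)\le C\operatorname{opt}\big(c\,n(T_\ell)\big)\qquad\text{for all }\ell, \tag{1}$$
with $c,C>0$ independent of the right-hand side. This implies the weaker property of **rate optimality**: for every $s>0$,
$$\sup_\ell\,(n(T_\ell)+1)^s\eta(T_\ell)\le C(s)\sup_N\,(N+1)^s\operatorname{opt}(N). \tag{2}$$

### Previous results

*Rates.* Rate optimality is well understood for residual estimators [BDD, S1, CKNS]. The general theory [CFPP] uses stability, reduction, discrete reliability and quasi-orthogonality. Recently, Diening and Storn [DS] obtained optimal rates for any bulk parameter below one, and Li [L] obtained them for maximum marking.

*Instance optimality.* It can be achieved by adding a coarsening step; see [BDD] and, recently, [FGN]. Without coarsening, Diening, Kreuzer and Stevenson [DKS] proved it for a modified maximum strategy and the two-dimensional Poisson problem. Extensions appear in [KS, IP]. These proofs use an energy structure and combinatorial properties of planar bisection. I know of no such result in dimension three or higher, or for nonsymmetric problems.

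*Built-in estimators.* The built-in estimators of least-squares and DPG methods have no mesh-size factor, so the usual reduction argument fails; see the survey [Br]. Plain convergence is known for least squares [FP]. Optimal rates were proved with alternative estimators, for least squares [CP] and lowest-order DPG [CH]. Dahmen [D] recently proved linear convergence and rate optimality for the built-in least-squares estimator, under visibility and approximability conditions on the data. I know of no optimality theorem for the built-in DPG estimator.

### What is new

Theorem 1 derives (1) from a single inequality, with no use of reduction, quasi-orthogonality or linear convergence. It yields instance optimality for:

1. Every method with stability, discrete reliability and quasi-monotonicity, for the same bulk parameters as in [CFPP]. This includes conforming elements of any degree in any dimension, also for nonsymmetric problems (Section 4).
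2. Least-squares methods with the built-in estimator, for all $L^2$ data and bounded coefficients. There is no oscillation term, and $C$ can be arbitrarily close to $1$ (Theorem 6).
3. The fully discrete ultraweak DPG method of [H, §2.3] with its built-in estimator, for diffusion in any dimension and degree and for Kirchhoff–Love plates (Theorem 9).
4. The three primal hybrid plate methods of [H], for which we also supply a reliable and efficient estimator (Theorem 10).

Theorem 11 shows that least squares with classical Dörfler marking does not even satisfy (2) uniformly over $L^2$ data.

As in [DKS], optimality refers to the number of elements, and the discrete problems are solved exactly. We do not claim instance optimality of the cumulative work.

*Credit for ideas.* The budget argument is inspired by the pricing method of Bar-Yehuda and Even [BE]. For mesh-independent indicators and no mesh closure, our rule orders the refinements as Binev's tree algorithm [B] does; see also [BFV]. That algorithm approximates a known function, whereas our indicators change globally after every solve.

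## 2. Meshes and algorithm

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polyhedron. Let $T_0$ be a conforming simplicial mesh satisfying the matching condition of [S2]. Let $\mathbb F$ be the set of all closed simplices obtainable from $T_0$ by newest vertex bisection, and let $\mathbb T$ be the set of conforming meshes made of them.

Write $\operatorname{gen}K$ for the generation of $K$, and $h_K=|K|^{1/d}$. Let $\operatorname{Anc}(T)\subset\mathbb F$ be the set of simplices that were bisected to obtain $T$, so that $\#\operatorname{Anc}(T)=n(T)$. Let $\operatorname{refine}(T,M)$ be the coarsest conforming refinement of $T$ in which all elements of $M$ are bisected.

Constants in $\lesssim$ and $\approx$ depend only on $\Omega$, $T_0$, the differential operator and the polynomial degrees. We use the following standard facts [BDD, S2, CKNS].

- **(R1)** $\mathbb F$ contains finitely many similarity classes. Touching elements of a mesh have comparable size. The simplices of one generation form a mesh in $\mathbb T$.
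- **(R2)** The overlay $T\oplus T_*$ of two meshes lies in $\mathbb T$, and $\operatorname{Anc}(T\oplus T_*)=\operatorname{Anc}(T)\cup\operatorname{Anc}(T_*)$.
- **(R3)** If $T_{j+1}=\operatorname{refine}(T_j,M_j)$ for all $j$, then $n(T_\ell)\le C_{\rm cl}\sum_{j<\ell}\#M_j$.
- **(R4)** For each new element $K'$ of $\operatorname{refine}(T,M)$ there is $K\in M$ with $\operatorname{gen}K'\le\operatorname{gen}K+1$ and $\operatorname{dist}(K,K')\lesssim h_{K'}$.

For $U\subset T$, let $\mathcal N_T(U)$ be the set of elements of $T$ touching an element of $U$. Its $r$-fold iterate is $\mathcal N_T^r(U)$. We drop the index $T$ when it is clear.

An *estimator* assigns a number $\eta(T,K)\ge0$ to each $K\in T\in\mathbb T$. For $S\subset\mathbb F$ put
$$\eta(T;S)^2=\sum_{K\in T\cap S}\eta(T,K)^2,\qquad \eta(T)=\eta(T;T).$$
On $T_\ell$ we abbreviate these to $\eta_\ell(K)$, $\eta_\ell(S)$ and $\eta_\ell$.

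**Algorithm (Dörfler marking with budgets).** Choose bulk parameters $\theta_\ell\in(0,1)$. Set $b_0(K)=1$ for $K\in T_0$. For $\ell=0,1,\dots$:

1. Solve on $T_\ell$ and compute the indicators. Stop if $\eta_\ell=0$.
2. Put $t_\ell(K)=b_\ell(K)/\eta_\ell(K)^2\in(0,\infty]$. Let $\tau_\ell$ be the smallest number for which
$$M_\ell=\{K\in T_\ell:t_\ell(K)\le\tau_\ell\}\quad\text{satisfies}\quad \eta_\ell(M_\ell)^2\ge\theta_\ell\,\eta_\ell^2 .$$
3. Set $T_{\ell+1}=\operatorname{refine}(T_\ell,M_\ell)$.
4. Give each new element the budget $b_{\ell+1}(K)=1$. For $K\in T_\ell\cap T_{\ell+1}$ set
$$b_{\ell+1}(K)=b_\ell(K)-\tau_\ell\,\eta_\ell(K)^2 .$$

Surviving elements are unmarked, so budgets remain positive. Marking costs one sort. If all budgets were kept equal to $1$, this would be classical Dörfler marking, up to ties.

## 3. The main theorem

For $T,T_*\in\mathbb T$ let
$$R=R(T,T_*)=T\cap\operatorname{Anc}(T_*)=T\setminus(T\oplus T_*)$$
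be the set of elements of $T$ that are subdivided in $T_*$.

**Comparison property.** There are $r\in\mathbb N_0$ and $C_1,C_2\ge1$ such that
$$\eta(T)^2\le C_1\,\eta\big(T;\mathcal N_T^r(R)\big)^2+C_2\,\eta(T_*)^2\qquad\text{for all }T,T_*\in\mathbb T. \tag{C}$$

**Theorem 1.** Assume (C), and let $C_{\rm nb}$ be the constant of Lemma 2 below.

(a) If $\theta_\ell=\theta<1/C_1$ for all $\ell$, then (1) holds with
$$c=\frac{1/C_1-\theta}{2C_{\rm cl}C_{\rm nb}},\qquad C^2=\frac{2C_2^2}{1-C_1\theta}.$$

(b) If $(\theta_\ell)$ is any prescribed sequence tending to zero, then for every $\epsilon\in(0,1)$, (1) holds with $C^2=C_2^2/(1-\epsilon)$. Here $c>0$ depends only on $\epsilon$, the sequence, $C_1$, $r$ and $T_0$.

The algorithm in (b) needs no knowledge of any constant.

The proof rests on two lemmas. The first attaches to a competitor $T_*$ one small set of simplices that serves for all meshes at once.

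**Lemma 2.** The set $S(T_*)=\bigcup_{T\in\mathbb T}\mathcal N^r_T\big(R(T,T_*)\big)$ satisfies $\#S(T_*)\le C_{\rm nb}\,n(T_*)$, where $C_{\rm nb}$ depends only on $T_0$ and $r$.

*Proof.* Fix $K_*\in\operatorname{Anc}(T_*)$. Suppose $K\in\mathcal N_T^r(K_*)$ for some mesh $T$ containing $K_*$. By (R1), $|K|\approx|K_*|$, and $K$ lies in a ball of radius $\lesssim h_{K_*}$ around $K_*$. Hence $K$ belongs to one of boundedly many generations. Simplices of one generation have disjoint interiors, so a volume count bounds the number of such $K$. Sum over $K_*$. ∎

The second lemma says that a small set cannot carry a large share of the estimator throughout the run. It holds for arbitrary indicators.

**Lemma 3.** Let $\ell\ge1$, let $\theta_j\le\theta$ for $j<\ell$, and put $\mu_\ell=\sum_{j<\ell}\#M_j$. For every finite $S\subset\mathbb F$ there is $j<\ell$ with
$$\eta_j(S)^2\le\Big(\theta+\frac{\#S}{\mu_\ell}\Big)\eta_j^2 .$$

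*Proof.* Say that in step $j$ the element $K\in T_j$ *pays*
$$p_j(K)=\min\{b_j(K),\ \tau_j\eta_j(K)^2\}.$$
If $K$ survives the step, its budget decreases by exactly $p_j(K)$. In its last step it pays at most its remaining budget, and it pays all of it if it is marked. Thus every simplex pays at most $1$ in total, and every marked simplex has paid exactly $1$. No simplex is marked twice. With $W_j=\tau_j\eta_j^2>0$ we get
$$\mu_\ell\le\sum_{j<\ell}\sum_{K\in T_j}p_j(K)\le\sum_{j<\ell}W_j. \tag{3}$$

Let $M_j^\circ=\{K\in T_j:t_j(K)<\tau_j\}$. Minimality of $\tau_j$ gives $\eta_j(M_j^\circ)^2<\theta\eta_j^2$. Every $K\in T_j\setminus M_j^\circ$ pays exactly $\tau_j\eta_j(K)^2$. Therefore
$$\#S\ \ge\ \sum_{j<\ell}\ \sum_{K\in (S\cap T_j)\setminus M_j^\circ}p_j(K)\ \ge\ \sum_{j<\ell}W_j\Big(\frac{\eta_j(S)^2}{\eta_j^2}-\theta\Big). \tag{4}$$
The smallest bracket is thus at most $\#S/\sum_jW_j$. By (3), this is at most $\#S/\mu_\ell$. ∎

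*Proof of Theorem 1.* If $T$ refines $T_*$, then $R=\emptyset$. So (C) gives
$$\eta_\ell^2\le C_2\eta_j^2\qquad(j\le\ell). \tag{5}$$
The case $\ell=0$ is trivial. Let $\ell\ge1$, let $n(T_*)\le c\,n(T_\ell)$, and put $S=S(T_*)$. For every $j$, (C) implies
$$\eta_j^2\le C_1\eta_j(S)^2+C_2\eta(T_*)^2. \tag{6}$$

(a) Lemma 2 and (R3) give $\#S/\mu_\ell\le c\,C_{\rm cl}C_{\rm nb}$. Lemma 3 then provides $j<\ell$ with
$$C_1\eta_j(S)^2\le\tfrac12(1+C_1\theta)\,\eta_j^2 .$$
Absorb this term in (6) and use (5).

(b) Choose $i$ such that $C_1\theta_j\le\epsilon/2$ for $j\ge i$. There are fewer than $D=2^{i+1}\#T_0$ simplices of generation at most $i$. By (R4), all other simplices make their payments after step $i$. Put
$$c=\min\Big\{\frac{\epsilon}{4C_1C_{\rm cl}C_{\rm nb}},\ \frac1{2C_{\rm cl}D}\Big\}.$$
If $n(T_\ell)<2C_{\rm cl}D$, then $T_*=T_0$ and (5) suffices. Otherwise the argument for (3) gives
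$$\sum_{i\le j<\ell}W_j\ge\mu_\ell-D\ge \frac{n(T_\ell)}{2C_{\rm cl}}.$$
Apply (4) to these steps only, with $\theta=\epsilon/(2C_1)$. It yields $j<\ell$ with $C_1\eta_j(S)^2\le\epsilon\,\eta_j^2$. Conclude by (6) and (5). ∎

Whenever $\eta(T)$ is equivalent to an error quantity $E(T)$, Theorem 1 gives
$$E(T_\ell)\lesssim\min\{E(T):n(T)\le c\,n(T_\ell)\}.$$

## 4. Residual estimators

Consider three properties from [CFPP]. They are required whenever $\hat T$ refines $T$, with some number $\mathrm d(T,\hat T)\ge0$.

- *Stability:* $\eta(T;T\cap\hat T)\le\eta(\hat T;T\cap\hat T)+C_{\rm st}\,\mathrm d(T,\hat T)$.
- *Discrete reliability:* $\mathrm d(T,\hat T)\le C_{\rm rel}\,\eta\big(T;\mathcal N_T^r(T\setminus\hat T)\big)$.
- *Quasi-monotonicity:* $\eta(\hat T)\le C_{\rm mon}\,\eta(T)$, with $C_{\rm mon}\ge1$.

**Theorem 4.** Under these three assumptions, the algorithm is instance optimal for every fixed $\theta<(1+C_{\rm st}^2C_{\rm rel}^2)^{-1}$.

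*Proof.* Take $\hat T=T\oplus T_*$ and $U=\mathcal N^r(R)$. Then
$$\eta(T)^2=\eta(T;R)^2+\eta(T;T\cap\hat T)^2\le\eta(T;U)^2+\big(C_{\rm mon}\eta(T_*)+C_{\rm st}C_{\rm rel}\,\eta(T;U)\big)^2 .$$
For any $\epsilon>0$, Young's inequality gives (C) with $C_1=1+(1+\epsilon)C_{\rm st}^2C_{\rm rel}^2$ and $C_2=(1+1/\epsilon)C_{\rm mon}^2$. Choose $\epsilon$ such that $C_1\theta<1$. ∎

As the basic example, consider
$$\mathcal Lu=-\operatorname{div}(a\nabla u)+\boldsymbol\beta\cdot\nabla u+\kappa u=f\in L^2(\Omega),\qquad u\in H_0^1(\Omega).$$
Assume that the coefficients are piecewise constant on $T_0$ and that the bilinear form is coercive. Let $u_T$ be the Galerkin solution with Lagrange elements of degree $p\ge1$. Write $\Pi_j$ for the elementwise $L^2$ projection onto the polynomials $P_j$, with $\Pi_j=0$ for $j<0$. Put
$$\eta(T,K)^2=h_K^2\|f-\mathcal Lu_T\|_K^2+h_K\|[a\nabla u_T\cdot \nu]\|^2_{\partial K\cap\Omega},$$
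$$E(T)^2=\|u-u_T\|_{H^1(\Omega)}^2+\sum_{K\in T}h_K^2\|f-\Pi_pf\|_K^2,$$
where $\nu$ is a unit normal and $[\cdot]$ denotes the jump.

**Corollary 5.** For every $d\ge2$ and $p\ge1$, the algorithm with $\theta$ as in Theorem 4 is instance optimal for the total error $E$.

*Proof.* The equivalence $\eta\approx E$ is standard. So are stability and discrete reliability, with $\mathrm d(T,\hat T)=\|u_{\hat T}-u_T\|_{H^1(\Omega)}$ and $r=1$ [CKNS, FFP]. Quasi-monotonicity follows from $\eta\approx E$, Céa's lemma and monotonicity of the oscillation. ∎

Our marked sets satisfy Dörfler's criterion. Hence, for fixed $\theta$, the known linear convergence results for this estimator [CFPP] remain valid.

## 5. Least-squares methods

Let $X$ be a finite product of spaces $H^1$, $H_0^1$, $H(\operatorname{curl})$, $H(\operatorname{div})$ and $L^2$. Let $X(T)\subset X$ be the corresponding product of Lagrange, Nédélec, Raviart–Thomas and discontinuous spaces of fixed degrees. These spaces are nested under refinement. By [SZ, FW], there are linear projections $P_T:X\to X(T)$ and an integer $r$ with
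$$\|P_Ty\|_{X(K)}\lesssim\|y\|_{X(\mathcal N^r(K))}\qquad(K\in T). \tag{7}$$

Let $L$ be a linear map from $X$ into a vector-valued $L^2$ space such that
$$\|Ly\|_K\lesssim\|y\|_{X(K)}\quad(K\in\mathbb F),\qquad \|y\|_X\lesssim\|Ly\|_\Omega .$$
This covers well-posed first-order systems on $X$ with $L^\infty$ coefficients, including indefinite ones. For $g\in L^2$, let $x_T$ minimize $\|g-Ly\|_\Omega$ over $X(T)$. The built-in estimator is
$$\eta(T,K)=\|g-Lx_T\|_K .$$
If $g=Lx$, then $\eta(T)\approx\|x-x_T\|_X$.

**Theorem 6.** Property (C) holds with $C_2=1$ and $C_1$ independent of $g$. Thus the algorithm is instance optimal for every fixed $\theta<1/C_1$. If $\theta_\ell\to0$, then for every $\epsilon>0$ there is $c>0$ such that, for all $g$ and $\ell$,
$$\|g-Lx_{T_\ell}\|_\Omega\le(1+\epsilon)\min_{n(T)\le c\,n(T_\ell)}\ \min_{y\in X(T)}\|g-Ly\|_\Omega .$$

*Proof.* We use the usual discrete reliability argument. Let $\hat T=T\oplus T_*$ and $y=x_{\hat T}-x_T$.

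If $K\notin\mathcal N^r(R)$, all elements of $\mathcal N^r(K)$ belong to $\hat T$. Copying degrees of freedom gives $y'\in X(T)$ with $y'=y$ on this patch. By (7), $P_Ty=P_Ty'=y$ on $K$.

Galerkin orthogonality on $\hat T$ and on $T$ now gives
$$\|Ly\|^2=(g-Lx_T,Ly)=\big(g-Lx_T,L(y-P_Ty)\big)\lesssim\eta\big(T;\mathcal N^r(R)\big)\,\|Ly\| .$$
Finally, $\eta(T)^2=\|Ly\|^2+\eta(\hat T)^2$ and $\eta(\hat T)\le\eta(T_*)$. This proves (C). Apply Theorem 1. ∎

## 6. DPG and hybrid methods

For these methods the trace spaces are not nested and the norms depend on the mesh. We prove (C) directly, without comparing discrete solutions on different meshes.

### 6.1 Setting

Following [H], we seek $u\in H_0^m(\Omega)$ with
$$w=\mathcal CAu,\qquad A^*w=f\in L^2(\Omega).$$
The tensor $\mathcal C$ is symmetric, positive definite and piecewise constant on $T_0$. We treat two cases, with $k$ the degree of the field variables.

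- **Diffusion:** $A=\nabla$, $A^*=-\operatorname{div}$, $m=1$, $d\ge2$, $k\ge0$.
- **Plate:** $A=D^2$, $A^*=\operatorname{div}\operatorname{Div}$, $m=2$, $d=2$, $k=0$. Here $w$ is symmetric, and $\Omega$ is simply connected as in [H].

Derivatives of piecewise functions are taken elementwise. Put
$$|||v|||_K=h_K^{-m}\|v\|_K+\|Av\|_K .$$
Poincaré's inequality reads $\min_{q\in P_{m-1}}|||v-q|||_K\lesssim\|Av\|_K$. Define
$$\operatorname{osc}(K)=h_K^m\|f-\Pi_{k-m}f\|_K,\qquad e(K)^2=\|w-\Pi_kw\|_K^2+\operatorname{osc}(K)^2,$$
$$\bar e(K)^2=e(K)^2+\|u-\Pi_ku\|_K^2 .$$
On sets of elements, these quantities are summed in squares.

Subdividing a simplex does not increase the sum of $e^2$ or of $\bar e^2$. Each element of $T\setminus R$ lies inside an element of $T_*$. Hence
$$e(T\setminus R)\le e(T_*),\qquad \bar e(T\setminus R)\le\bar e(T_*). \tag{8}$$

*Primal traces.* Let $W(T)\subset H_0^m(\Omega)$ be the Lagrange space of degree $k+1$ for diffusion, and the reduced Hsieh–Clough–Tocher (HCT) space for the plate. The nodal values of the latter are the values and gradients at the vertices. In both cases the local space contains $P_{k+m}$.

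*Dual traces.* We use the following functionals $\lambda$.

- Diffusion: $\lambda(v)=|F|^{-1}\int_Fvp$, for each face $F$ and each barycentric monomial $p$ of degree $k$ on $F$.
- Plate: the Morley functionals $\lambda(v)=v(z)$ for vertices $z$, and $\lambda(v)=\int_F\partial_{\nu_F}v$ for edges $F$ with a fixed normal $\nu_F$.

Let $\Lambda(K)$ be the set of functionals belonging to faces or vertices of $K$. Call $\lambda$ *interior* if its face or vertex is not contained in $\partial\Omega$. Let $\Psi_0(T)$ consist of the families $\psi=(\psi_K)_{K\in T}$ with
$$\psi_K(v)=\sum_{\lambda\in\Lambda(K)}c_{K,\lambda}\,\lambda(v|_K),\qquad\sum_{K:\,\lambda\in\Lambda(K)}c_{K,\lambda}=0\quad\text{for each interior }\lambda .$$
The sum $\psi(v)=\sum_K\psi_K(v)$ vanishes on $H_0^m(\Omega)$.

For diffusion, $\Psi(T):=\Psi_0(T)$ is the usual space of normal fluxes of degree $k$. For the plate, define $\Psi(T)\supset\Psi_0(T)$ in the same way, adding the edge means of $v$ to the functionals. This is the space of edgewise constant shear forces and moments, with constrained corner forces, from [H, §3.2].

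The exact dual trace is
$$\gamma_K(v)=(f,v)_K-(w,Av)_K .$$
Its sum $\gamma(v)=\sum_K\gamma_K(v)$ also vanishes on $H_0^m(\Omega)$.

### 6.2 Local approximation of traces

The next two lemmas need no additional regularity of $u$. They use nodal averaging and equilibration in the spirit of [LL]. For diffusion, closely related estimates appear in [V, EGSV]. On boundary faces, $[v]$ denotes the trace of $v$.

**Lemma 7.** For each piecewise polynomial $v$ of degree $k+m$ there is $Jv\in W(T)$ with
$$|||v-Jv|||_K\lesssim\sum_{F\cap K\ne\emptyset}\ \sum_{j<m}h_K^{j-m+1/2}\|[D^jv]\|_F . \tag{9}$$
Moreover, there is $\hat u\in W(T)$ with $|||u-\hat u|||_K\lesssim e(\mathcal N(K))$ for all $K\in T$.

*Proof.* At each interior node, take the nodal values of $Jv$ from one element containing the node. Set the boundary nodal values to zero.

Since $\Omega$ is Lipschitz, the elements containing a node are connected through faces containing it. A boundary node also lies on a boundary face. So a nodal value of order $j$ of $(v-Jv)|_K$ is a sum of boundedly many jumps of $D^jv$ at that node. Each jump is $\lesssim h_K^{-(d-1)/2}\|[D^jv]\|_F$. The corresponding basis function has $|||\cdot|||_K\lesssim h_K^{j-m+d/2}$. This proves (9).

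Let $Q_j$ be the averaged Taylor operator of degree $j$ on $K$ [BS, Ch. 4]. It is a uniformly $L^2(K)$-bounded projection onto $P_j$, and $AQ_{k+m}=Q_kA$. Since $\mathcal C$ is constant on $K$,
$$\|A(u-Q_{k+m}u)\|_K\lesssim\|(1-\Pi_k)Au\|_K\lesssim e(K).$$
Adding an element of $P_{m-1}$ gives $v|_K\in P_{k+m}$ with $|||u-v|||_K\lesssim e(K)$. For $j<m$ we have $[D^jv]=[D^j(v-u)]$. The trace inequality and (9) show that $\hat u=Jv$ has the stated property. ∎

**Lemma 8.** There is $\psi\in\Psi_0(T)$ with
$$|\gamma_K(v)-\psi_K(v)|\lesssim e(\mathcal N^2(K))\,\|Av\|_K\qquad\text{for all }K\in T,\ v\in H^m(K).$$

*Proof. Step 1: polynomial traces.* Let $w_K=\Pi_kw|_K$. We claim that
$$h_K^m\|f-A^*w_K\|_K\lesssim e(K).$$
For the plate this is immediate, because $A^*w_K=0$. For diffusion, put $g=\Pi_{k-1}f-A^*w_K$ and let $\beta_K$ be the element bubble. The claim follows from
$$\|g\|_K^2\lesssim(g,\beta_Kg)_K=(\Pi_{k-1}f-f,\beta_Kg)_K+(w-w_K,\nabla(\beta_Kg))_K\lesssim h_K^{-1}e(K)\|g\|_K .$$
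Hence $\pi_K(v)=(A^*w_K,v)_K-(w_K,Av)_K$ satisfies
$$|\gamma_K(v)-\pi_K(v)|\lesssim e(K)\,|||v|||_K .$$

For diffusion, $\pi_K(v)=-\int_{\partial K}(w_K\cdot\nu)v$. For the plate, $\pi_K(v)=-\int_{\partial K}w_K\nu\cdot\nabla v$, and the tangential derivative integrates to vertex values. In both cases, $\pi_K=\sum_{\lambda\in\Lambda(K)}c_{K,\lambda}\lambda$ for suitable coefficients.

*Step 2: the constraints.* Each interior $\lambda$ has a dual function $\chi_\lambda\in H_0^m(\Omega)$, with $\lambda'(\chi_\lambda)=\delta_{\lambda\lambda'}$ for all $\lambda'$, supported on the elements sharing $\lambda$. For diffusion, take the face bubble times a polynomial. For the plate, take the suitably scaled vertex or edge basis function of the full HCT space. Scaling gives
$$|||\chi_\lambda|||_K\lesssim h_K^{d/2-m},\qquad|\lambda(v)|\lesssim h_K^{m-d/2}|||v|||_K .$$
Since $\gamma(\chi_\lambda)=0$, the defect in the constraint for $\lambda$ equals
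$$\sum_Kc_{K,\lambda}=\sum_K(\pi_K-\gamma_K)(\chi_\lambda).$$
For each interior $\lambda$, subtract this defect from one of the coefficients $c_{K,\lambda}$. We obtain $\psi^0\in\Psi_0(T)$ such that $\rho_K=\gamma_K-\psi_K^0$ satisfies
$$|\rho_K(v)|\lesssim e(\mathcal N(K))\,|||v|||_K,\qquad\sum_K\rho_K(v)=0\quad\text{for }v\in H_0^m(\Omega). \tag{10}$$

*Step 3: equilibration.* We correct $\psi^0$ so that the error vanishes on $P_{m-1}$ in every element.

Let $\varphi_z$ be the hat function, or the reduced HCT basis function, for the value at the vertex $z$. Including the boundary vertices, $\sum_z\varphi_z=1$. Let $T_z$ be the set of elements containing $z$. For $K\in T_z$ define
$$g_{z,K}(q)=\rho_K(\varphi_zq),\qquad q\in P_{m-1}.$$
By (10), $|g_{z,K}(q)|\lesssim e(\mathcal N(K))\,|||q|||_K$. If $z$ is interior, then $\varphi_zq\in H_0^m(\Omega)$, and so $\sum_{K\in T_z}g_{z,K}=0$.

For a face $F$, define $q_Fv\in P_{m-1}$ as follows. For diffusion it is the mean of $v$ on $F$. For the plate it is the affine function with the same endpoint values and the same mean normal derivative on $F$ as $v$. The map $q_F$ reproduces $P_{m-1}$ and is bounded in $|||\cdot|||_K$ for $K\supset F$. It involves only functionals belonging to $F$ and its vertices.

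Choose a rooted spanning tree of $T_z$ with respect to adjacency through faces. If $z\in\partial\Omega$, choose a root that has a boundary face. Let $G_K$ be the sum of the $g_{z,K'}$ over the subtree rooted at $K$. Build a family $\delta^z$ from these contributions:

- For each non-root $K$, with parent $K'$ and common face $F$, add $G_K\circ q_F$ on $K$ and $-G_K\circ q_F$ on $K'$.
- If $z\in\partial\Omega$, add $G_{\rm root}\circ q_F$ on the root, where $F$ is a boundary face of the root.

Each contribution lies in $\Psi_0(T)$. For interior $z$ we have $G_{\rm root}=0$. In both cases, therefore, $\delta_K^z=g_{z,K}$ on $P_{m-1}$ for every $K\in T_z$.

The norms $|||\cdot|||_K$, $K\in T_z$, are uniformly equivalent on $P_{m-1}$, and $\#T_z\lesssim1$. Hence
$$|\delta_K^z(v)|\lesssim e(\mathcal N(T_z))\,|||v|||_K .$$
Set $\psi=\psi^0+\sum_z\delta^z$. Then $|(\gamma_K-\psi_K)(v)|\lesssim e(\mathcal N^2(K))\,|||v|||_K$. Since $\sum_z\varphi_z=1$, the functional $\gamma_K-\psi_K$ vanishes on $P_{m-1}$. Poincaré's inequality finishes the proof. ∎

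### 6.3 The ultraweak DPG method

We recall the method from [H, §2.3]. The test space is $V=\prod_KV(K)$, where $V(K)=H^m(K)\times H(A^*,K)$ has the norm
$$\|(v,\zeta)\|_{V(K)}^2=\|v\|_K^2+\|Av\|_K^2+\|\zeta\|_K^2+\|A^*\zeta\|_K^2 .$$
A trial function $y=(u',w',\operatorname{tr}\hat u,\psi)\in\mathcal U(T)$ consists of two $L^2$ fields and two skeleton traces. The traces carry the minimal extension norms. The bilinear form is $B=\sum_KB_K$, with
$$B_K\big(y,(v,\zeta)\big)=(\mathcal C^{-1}w'-A\hat u,\zeta)_K+(\hat u-u',A^*\zeta)_K-(w',Av)_K-\psi_K(v).$$
The exact solution $x=(u,w,\operatorname{tr}u,\gamma)$ satisfies $B(x,(v,\zeta))=-(f,v)$. By [H, Theorem 6 and its proof], uniformly in $T$,
$$\|y\|_{\mathcal U(T)}\approx\|B(y,\cdot)\|_{V'} . \tag{11}$$

The discrete trial space is $\mathcal U_h=P_k(T)\times P_k(T)\times\operatorname{tr}W(T)\times\Psi(T)$, with vector or tensor values where appropriate. The discrete test space $V_h$ is $P_{k+d}(T)\times P_{k+2}(T)$ for diffusion [GQ], and $P_3(T)\times P_4(T)$ for the plate [FH]. The method computes $x_T\in\mathcal U_h$ and $\varepsilon_T\in V_h$ with
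$$(\varepsilon_T,\mathbf v)_V=B(x-x_T,\mathbf v)\quad(\mathbf v\in V_h),\qquad B(y,\varepsilon_T)=0\quad(y\in\mathcal U_h).$$

There is a uniformly bounded Fortin operator $\mathcal F(v,\zeta)=(\mathcal F_1v,\mathcal F_2\zeta)$ from $V$ to $V_h$. It satisfies $B(y,\mathbf v-\mathcal F\mathbf v)=0$ for all $y\in\mathcal U_h$, and
$$\Pi_{k-m}(v-\mathcal F_1v)=0,\qquad\|v-\mathcal F_1v\|_K\lesssim h_K^m\|Av\|_K . \tag{12}$$
For diffusion this is [GQ, Lemmas 3.1–3.3].

For the plate, $\mathcal F_2$ is the operator $\Pi^{\rm dDiv}$ of [FH]. By [FH, Lemma 11], there is a bounded map $I_0:H^2(K)\to P_3$ preserving the Morley functionals and the edge means. Fix one such map for each similarity class, and put $I=\Pi_2+I_0(1-\Pi_2)$. This map preserves the same functionals and reproduces $P_2$. Integration by parts and scaling give
$$\Pi_0D^2(v-Iv)=0,\qquad|||v-Iv|||_K\lesssim\|(1-\Pi_0)D^2v\|_K . \tag{13}$$
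So $\mathcal F_1=I$ has all the required properties.

The built-in estimator, with its usual data term [CDG], and the total error are
$$\eta(T,K)^2=\|\varepsilon_T\|_{V(K)}^2+\operatorname{osc}(K)^2,\qquad E(T)^2=\|x-x_T\|_{\mathcal U(T)}^2+\operatorname{osc}(T)^2 .$$

**Theorem 9.** For diffusion and for the plate, $\eta\approx E$ and (C) holds with $r=2$. Hence the adaptive DPG method is instance optimal for $E$, for every sufficiently small fixed $\theta$ and for every sequence $\theta_\ell\to0$.

*Proof.* By (11), $\eta\lesssim E$. For $\mathbf v=(v,\zeta)\in V$, the Fortin property and (12) give
$$B(x-x_T,\mathbf v)=(\varepsilon_T,\mathcal F\mathbf v)_V-(f,v-\mathcal F_1v)\lesssim\eta(T)\|\mathbf v\|_V .$$
The discrete fields are piecewise polynomials of degree $k$, so $\bar e(T)\le E(T)$. Together with (11),
$$\bar e(T)\le E(T)\approx\eta(T)\qquad\text{for all }T\in\mathbb T. \tag{14}$$

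Take $y=(\Pi_ku,\Pi_kw,\operatorname{tr}\hat u,\psi)\in\mathcal U_h$, with $\hat u$ and $\psi$ from Lemmas 7 and 8. Estimating each term of $B_K$ gives
$$|B_K(x-y,\mathbf v)|\lesssim\bar e(\mathcal N^2(K))\,\|\mathbf v\|_{V(K)} .$$
The discrete equations imply $\|\varepsilon_T\|_V^2=B(x-y,\varepsilon_T)$. Since also $\operatorname{osc}(K)^2\le\eta(T,K)\,\bar e(K)$, we obtain
$$\eta(T)^2\lesssim\sum_{K\in T}\eta(T,K)\,\bar e(\mathcal N^2(K)).$$
If $K\notin\mathcal N^2(R)$, then $\mathcal N^2(K)\subset T\setminus R$. Split the sum accordingly. Finite overlap, (8) and (14) give
$$\eta(T)^2\lesssim\eta\big(T;\mathcal N^2(R)\big)\,\bar e(T)+\eta(T)\,\bar e(T_*)\lesssim\eta(T)\Big(\eta\big(T;\mathcal N^2(R)\big)+\eta(T_*)\Big).$$
This proves (C). ∎

### 6.4 Primal hybrid plate methods

Eliminating the multiplier from a primal hybrid method of [H, §§3.2–3.4] leaves the problem
$$u_T\in Z(T),\qquad(\mathcal CD^2u_T,D^2v)=(f,v)\quad\text{for all }v\in Z(T).$$
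In each case, the Morley functionals of $v\in Z(T)$ are single-valued and vanish on $\partial\Omega$. Subject to this, the spaces are as follows.

- For the first two methods, $Z(T)$ consists of the piecewise cubics whose edge means are also single-valued and vanish on $\partial\Omega$.
- For the third method, $Z(T)$ consists of the functions in $H_0^1(\Omega)$ that lie elementwise in $P_3+(P_4\cap H_0^1(K))$.

Each space has an elementwise interpolation $I:H_0^2(\Omega)\to Z(T)$ satisfying (13). For the first two methods it was constructed above. For the third, use the twelve degrees of freedom from [H, §3.4]: vertex values, edge moments against $P_1$, and mean normal derivatives. The proof below also covers the Morley element, with its canonical interpolation.

Define
$$\eta(T,K)^2=h_K^4\|f\|_K^2+\|(1-\Pi_0)D^2u_T\|_K^2+\sum_{F\subset\partial K}h_K^{-1}\|[\nabla u_T]\|_F^2,$$
$$E(T)^2=\|D^2(u-u_T)\|^2+e(T)^2 .$$
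The quantity $E$ also controls the multiplier error. Indeed, by the quasi-optimality theorems and the dual characterization of the trace norms in [H], together with (13) and Lemma 8, that error is $\lesssim e(T)$.

**Theorem 10.** For each of these methods, $\eta\approx E$ and (C) holds with $r=3$. Hence the adaptive method is instance optimal for $E$, for every sufficiently small fixed $\theta$ and for every sequence $\theta_\ell\to0$.

*Proof.* Put $\xi=u-u_T$ and $w_T=\mathcal CD^2u_T$.

*Efficiency.* The jump $[\nabla u_T]=-[\nabla\xi]$ has mean zero on every edge. By the trace and Poincaré inequalities, $h_K^{-1/2}\|[\nabla u_T]\|_F$ is bounded by a multiple of $\|D^2\xi\|$ on the elements adjacent to $F$. With the triangle inequality for the volume term,
$$\eta(T;U)\lesssim\|D^2\xi\|+e(U)\qquad\text{for every }U\subset T. \tag{15}$$

*Reliability.* Choose a piecewise quadratic $v$ with $|||u_T-v|||_K\lesssim\|(1-\Pi_0)D^2u_T\|_K$. The jump $[u_T]$ vanishes at the vertices, so $\|[u_T]\|_F\lesssim h_K\|[\nabla u_T]\|_F$. By (9), the function $\tilde u=Jv\in H_0^2(\Omega)$ satisfies
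$$|||u_T-\tilde u|||_K\lesssim\eta(T;\mathcal N(K)). \tag{16}$$
For $\phi\in H_0^2(\Omega)$, the discrete equation and (13) give
$$(w-w_T,D^2\phi)=(f,\phi-I\phi)-\big((1-\Pi_0)w_T,D^2(\phi-I\phi)\big)\lesssim\sum_K\eta(T,K)\,\|(1-\Pi_0)D^2\phi\|_K . \tag{17}$$
Take $\phi=u-\tilde u$ and use (16). This gives $\|D^2\xi\|^2\lesssim\eta(T)\big(\|D^2\xi\|+\eta(T)\big)$, and hence $\|D^2\xi\|\lesssim\eta(T)$. The triangle inequality then yields $e(T)\lesssim\eta(T)$. Thus $\eta\approx E$.

*Comparison.* Let $\psi$ be as in Lemma 8. We have $\psi(u_T)=0$ and $\psi(\tilde u)=\gamma(\tilde u)=0$. Using $(w_T,D^2u_T)=(f,u_T)$, we find
$$(w-w_T,D^2\xi)=(w-w_T,D^2u)+\gamma(u_T)=(w-w_T,D^2u)+(\gamma-\psi)(u_T-\tilde u).$$
Apply (17) with $\phi=u$, Lemma 8 and (16). Then split the sum at $\mathcal N^2(R)$ and use (8):
$$\|D^2\xi\|^2\lesssim\sum_K\eta(T;\mathcal N(K))\,e(\mathcal N^2(K))\lesssim\eta\big(T;\mathcal N^3(R)\big)\,e(T)+\eta(T)\,e(T_*).$$
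Combine this with (15) for $U=T\setminus R$, with (8), and with $e\lesssim\eta$ on both meshes:
$$\eta(T)^2\lesssim\eta(T;R)^2+\eta(T_*)^2+\eta(T)\Big(\eta\big(T;\mathcal N^3(R)\big)+\eta(T_*)\Big).$$
Young's inequality gives (C). ∎

## 7. Classical Dörfler marking does not suffice

Let $\Omega=(0,1)^2$. Consider the lowest-order least-squares method for the Poisson problem. It minimizes
$$\|f+\operatorname{div}\sigma\|^2+\|\sigma-\nabla v\|^2$$
over lowest-order Raviart–Thomas fields $\sigma$ and continuous piecewise affine $v\in H_0^1(\Omega)$. Let $\eta$ be its built-in estimator.

*Classical marking* sorts the elements by decreasing indicator, breaking ties by a fixed ordering of $\mathbb F$. It takes the shortest initial segment that satisfies the bulk criterion.

**Theorem 11.** Let $\theta\in(0,1)$ and $0<s\le1/2$. With classical marking, no constant independent of $f\in L^2(\Omega)$ makes (2) true. In particular, (1) fails.

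*Proof.* Fix an integer $p\ge1$. For a large integer $q$ put
$$\alpha=(1-\theta)/q,\qquad\beta=3\alpha/2,\qquad\omega=\theta-p\beta .$$
Choose $q$ such that $p\beta\le1/p$ and $\omega>\beta$. Pick distinct points $x_0,y_1,\dots,y_p,z_1,\dots,z_q$ in $\Omega$ that lie on no edge of any simplex in $\mathbb F$. Let $\mu$ be the probability measure with mass $\omega$ at $x_0$, mass $\beta$ at each $y_i$, and mass $\alpha$ at each $z_i$.

*A model run.* Run classical marking with the squared indicators $\mu(K)$. Call a simplex *crowded* if it contains at least two of the points. A crowded simplex has mass at least $2\alpha>\beta$. The only uncrowded element that can have mass above $\beta$ is the one containing $x_0$, and its mass $\omega$ is below $\theta$. So whenever a crowded element exists, one is marked.

Only finitely many simplices of $\mathbb F$ are crowded. Hence none remains after some step $\ell_0$. From then on, exactly the $p+1$ elements containing $x_0,y_1,\dots,y_p$ are marked.

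By (R4), an element $K'$ created after step $\ell_0$ lies within distance $\lesssim h_{K'}$ of one of these $p+1$ points. So the elements containing the $z_i$ have generation at most some $G$ throughout the run. Increase $G$ until no simplex of generation $G$ is crowded.

*The data.* For $K\in\mathbb F$ with children $K',K''$, put $H_K=|K|^{-1/2}(1_{K'}-1_{K''})$. Let $n>G$ be large. To $x_0$ and each $y_i$ assign the simplex of generation $n$ containing it. To each $z_i$ assign the simplex of generation $G$ containing it. Summing over the assigned simplices, set
$$f=\sum\mu(K)^{1/2}H_K,\qquad\text{so that }\|f\|=1 .$$

By (R4), the elements of the model mesh $T_\ell$ have generation at most $\ell$. So for $\ell\le n$, each assigned simplex lies inside an element of $T_\ell$. Then $\Pi_0f=0$ on $T_\ell$, the least-squares solution is zero, and
$$\eta(T_\ell,K)^2=\|f\|_K^2=\mu(K).$$
By induction, the true run coincides with the model run up to step $n$. For $n\ge2\ell_0$ we conclude that
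$$\eta(T_n)=1,\qquad\#T_n-\#T_0\ge pn/2. \tag{18}$$

*The best meshes.* By $H^2$ regularity on the square and the standard interpolation estimates, every mesh satisfies
$$\eta(T)\lesssim\|f-\Pi_0f\|+\max_{K\in T}h_K .$$
Let $n$ be large compared with $q(G+1)$. By (R3), a mesh with at most $2C_{\rm cl}n$ additional elements resolves the terms of $f$ at $x_0$ and at all $z_i$. On this mesh, $\|f-\Pi_0f\|^2\le p\beta\le1/p$. A mesh with at most $3C_{\rm cl}pn$ additional elements resolves all of $f$.

Overlaying these meshes with uniform ones gives
$$\operatorname{opt}(N)\lesssim(N+1)^{-1/2}+\begin{cases}1,&N<4C_{\rm cl}n,\\ p^{-1/2},&4C_{\rm cl}n\le N<6C_{\rm cl}pn,\\ 0,&\text{otherwise},\end{cases}$$
with a constant independent of $p$, $q$ and $n$. Since $s\le1/2$,
$$\sup_N\,(N+1)^s\operatorname{opt}(N)\lesssim n^s+p^{-1/2}(pn)^s\lesssim n^s .$$
By (18), the left side of (2) is at least $(pn/2)^s$. Any constant in (2) is therefore $\gtrsim p^s$, and $p$ was arbitrary. ∎

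Theorem 11 concerns uniformity in the data. It does not exhibit a single $f$ with a suboptimal asymptotic rate. It shows that a uniform optimality theorem needs either a condition on the data, as in [D], or a change to the classical algorithm. By Theorem 6, one budget per element is enough.
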